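\documentclass[10pt]{report}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{chapter}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Ww}{\mathbb{W}}
\newcommand{\MS}{\mathit{MString}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\kb}{\bar{\kappa}}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\Fb}{\bar{F}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{\bf The Symplectic Group $Sp(7)$ Is Not a Framed Boundary}
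\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A compact Lie group with its invariant framing defines an element of the stable homotopy groups of spheres. Eight simple groups, all of rank at most three, are known to give nonzero elements, and the literature states that there are no others. We show that there is another: $Sp(7)$ represents a nonzero element of the $105$-stem, with image $w\kb^{3}$ in topological modular forms. We first use the null-homotopy at the top of Ullman's equivariant tower of isometries to show that many string structures on a classical group bound. We then use norms in Morava $E$-theory to write the class of $Sp(|F|-1)$, for each nontrivial subgroup $F$ of the quaternion group, as an Euler class times an explicit unit. We also prove that $Sp(n)$ is a string boundary for every $n\geqslant 8$. It follows that topological modular forms detect $Sp(n)$ exactly when $n$ is $1$, $2$, $3$ or $7$.
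\end{abstract}

\tableofcontents

\chapter{Introduction}

\section{Motivation - Lie Groups as Framed Manifolds}

Miller \cite{Miller} proved that Stiefel manifolds, and in particular the classical groups, split stably into Thom spaces over Grassmannians. Ullman \cite{Ullman} replaced this splitting by a tower which exists for the space of isometries between any two representations. The top piece of either construction is a stable framing of the group, obtained from the polar decomposition of matrices. Consecutive maps in the tower compose to zero, so this framing bounds, and it does so equivariantly.

A compact Lie group $G$ of dimension $d$ has a second natural framing, given by translation. Its bordism class $[G]\in\pi_{d}^{s}$ is much harder to determine. The problem was raised by Gershenson \cite{Gershenson} and was taken up by Atiyah and Smith \cite{AS}, Becker and Schultz \cite{BS}, Knapp \cite{Knapp} and Ossa \cite{Ossa}, among others. Ossa proved that $72[G]=0$ for connected $G$ of positive dimension. Becker and Schultz conjectured that $[G]=0$ once the rank is about $10$ or more. The simple groups known to give nonzero classes are the following; see \cite{Mi18} for proofs and attributions.
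$$\begin{array}{c|cccccccc}
G&SU(2)&SO(3)&SU(3)&Sp(2)&SO(5)&G_{2}&SU(4)&Sp(3)\\ \hline
{[G]}&\nu&2\nu&\bar{\nu}&\beta_{1}&2\beta_{1}&\kappa&\eta\kappa&\eta\kb+\sigma^{3}
\end{array}$$
All of these are detected by the spectrum $\tmf$ of topological modular forms; compare \cite{Hopkins}.

Minami \cite{Mi07} showed that several infinite families bound, including the groups $Sp(8n)$. In \cite{Mi16} he stated that $[Sp(n)]=0$ for all $n\geqslant 4$, with similar statements for the other simple groups. The table is described as complete in \cite{Mi18} and \cite{Mi24}.

\section{How to Find Another Class}

Our main result is that the table is not complete. Let $\kb\in\pi_{20}^{s}$ and $w\in\pi_{45}^{s}$ be the usual classes, named as in \cite{BMQ}.

\begin{thm}\label{main}
The class $[Sp(7)]\in\pi_{105}^{s}$ is nonzero. Its image in $\pi_{105}\tmf$ is the nonzero element $w\kb^{3}$. In particular $Sp(7)$ with its invariant framing is neither a framed boundary nor a string boundary.
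\end{thm}

This contradicts the statement of \cite{Mi16}. Remark \ref{gap} explains why the argument offered for that statement cannot be correct.

We deduce Theorem \ref{main} from an exact formula. Let $E$ be Morava $E$-theory of height two at the prime $2$. The quaternion group $Q_{8}$ acts on $E$. Let $Z$ be the centre of $Q_{8}$ and let $\sigma$ denote the sign representation of $Z$. For a subgroup $F$ of $Q_8$ containing $Z$, let $\rb$ be the reduced regular representation of $F/Z$ and put
$$W:=\rb\oplus 3\Ind_{Z}^{F}\sigma.$$
We write $e_{W}:S^{0}\to S^{W}$ for its Euler class.

\begin{thm}\label{formula}
Let $G=Sp(|F|-1)$ and $d=\dim G$. There is an element $u\in\pi^{F}_{d+W}E$, whose underlying nonequivariant class is a unit, such that
$$[G]=e_{W}\cdot u\quad\text{in }\pi_{d}E^{hF}.$$
\end{thm}

The three possible orders of $F$ give $Sp(1)$, $Sp(3)$ and $Sp(7)$. Thus the new example continues a pattern already present in the table. We also show that the pattern stops there, as far as string bordism can tell.

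\begin{thm}\label{large}
With their invariant framings, the following groups are string boundaries:
\begin{itemize}
\item $Sp(n)$ for $n\geqslant 8$;
\item $SU(n)$ for $n\geqslant 9$;
\item $Spin(n)$ for $n\geqslant 19$ and $n\neq 25,26$.
\end{itemize}
Every simply connected simple group of rank at least $10$ has zero class in $\pi_{*}\tmf$.
\end{thm}

\begin{cor}\label{list}
The image of $[Sp(n)]$ in $\pi_{*}\tmf$ is nonzero if and only if $n\in\{1,2,3,7\}$.
\end{cor}

We do not settle the conjecture of Becker and Schultz in framed bordism. We also determine $[Sp(7)]$ only modulo the kernel of the map to $\tmf$.

The idea of the proof is as follows. The string structures on $G=Sp(n)$ are indexed by the powers $J^{k}$ of a unit $J\in\MS^{0}(G)$, with $k=0$ giving the invariant framing. The null-homotopy at the top of Ullman's tower shows that the structures with $1\leqslant k\leqslant n$ bound. Hence $[G]$ is the integral over $G$ of any polynomial in $J$ of degree at most $n$ and constant term $1$. In $E$-theory we are free to use polynomials with coefficients in the Burnside ring of $F$. When $n=|F|-1$, a norm construction produces such a polynomial which is divisible by $e_{W}$. The quotient integrates to a confluent Vandermonde determinant in the $x$-coordinates of the points of order three on an elliptic curve, and this is a unit.

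The construction was suggested by Looijenga's description of the moduli space of $Sp(n)$-bundles on an elliptic curve as a projective space \cite{Looijenga}, and by its role in equivariant elliptic cohomology \cite{LY}. Neither is used in the proofs.

\section{Chapter Layouts}

Chapter \ref{ch2} collects the known results that we use; nothing in it is new. Chapter \ref{ch3} proves that the twisted string structures bound and deduces Theorem \ref{large}. Chapter \ref{ch4} builds the element $u$ and proves that $[G]=e_{W}u$. Chapter \ref{ch5} computes the underlying class of $u$, which completes the proof of Theorem \ref{formula}. Chapter \ref{ch6} deduces Theorem \ref{main} and Corollary \ref{list}, and ends with a conjecture.

\section{Conventions}

Inversion exchanges the left and right invariant framings, so their classes agree up to sign. We use the right invariant one. It gives a fundamental class $\mu\in\pi_{d}(\Sigma^{\infty}_{+}G)$, and $[G]=\langle 1,\mu\rangle$.

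Group actions on spectra are taken in the Borel sense unless we say otherwise. Thus $\pi^{F}_{V}X$ means $\pi_{0}\,\mathrm{map}(S^{V},X)^{hF}$. We write $\Ss$ for the sphere spectrum and $R^{X_{+}}$ for the spectrum of maps from $\Sigma^{\infty}_{+}X$ to $R$. Commutative ring spectra are $E_{\infty}$. Cohomology has integer coefficients unless others are shown.

\chapter{String Orientations, Norms and Morava E-Theory}\label{ch2}

\section{Twisting by Classes of Degree Four}\label{twists}

There is a cofibre sequence of connective spectra $\mathit{string}\to\mathit{spin}\to\Sigma^{3}H\Zz$. The $J$-homomorphism $\mathit{spin}\to gl_{1}\MS$ is canonically null on $\mathit{string}$, so it factors through a map of spectra
$$\tau:\Sigma^{3}H\Zz\to gl_{1}\MS.$$
See \cite[\S 8]{ABG}. A class $c\in H^{3}(X)$ therefore gives a unit $\tau(c)\in\MS^{0}(X)$. A class $c\in H^{4}(X)$ gives a local system $L_{c}$ of invertible $\MS$-modules on $X$. Write $\lambda=p_{1}/2$. We use three standard consequences.
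\begin{enumerate}
\item[(T1)] If $\zeta$ is a spin virtual bundle of rank zero, then $\MS\wedge S^{\zeta}\simeq L_{\lambda(\zeta)}$.
\item[(T2)] The string structures on a closed spin manifold $M$, if there are any, form a torsor over $H^{3}(M)$. Changing the structure by $c$ caps the fundamental class with $\tau(c)$. Changing a framing by a map $M\to Spin$ changes the string structure by the pullback of a fixed generator of $H^{3}(Spin)$.
\item[(T3)] Since $\pi_{3}\MS\otimes\Qq=0$, the map $\Sigma^3H\Zz\to gl_1(\MS_{\Qq})$ is null. We fix a null-homotopy. It trivializes each $L_{c}$ rationally, so by (T1) it gives multiplicative rational Thom classes for spin bundles. For a complex bundle with Chern roots $t_{i}$, this Thom class is the ordinary one times $\exp\sum_{i}b(t_{i})$. Here $b$ is an even power series with coefficients in $\pi_{*}\MS\otimes\Qq$.
\end{enumerate}

\section{Norms}

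Let $Z\leqslant F$ be finite groups and let $\Lambda$ be a commutative ring spectrum with trivial action. The norm $NX$ of a $\Lambda$-module $X$ with $Z$-action is the tensor product over $\Lambda$ of copies of $X$ indexed by $F/Z$. It carries an action of $F$. This is the Borel form of the construction of Hill, Hopkins and Ravenel \cite{HHR}. The functor $N$ is symmetric monoidal and takes $\Lambda\wedge S^{V}$ to $\Lambda\wedge S^{\Ind V}$.

If $A$ is a commutative $\Lambda$-algebra with $F$-action, then a $Z$-equivariant module map $\xi:X\to A$ has a norm $N\xi:NX\to A$. The underlying map of $N\xi$ is the product of the maps $f\circ\xi$, as $f$ runs over coset representatives.

\section{Morava E-Theory}

Let $C_{0}$ be the supersingular curve $y^{2}+y=x^{3}$ over $\mathbb{F}_{4}$, and let $\Ww$ be the ring of Witt vectors of $\mathbb{F}_{4}$. The spectrum $E$ is even periodic with $\pi_{0}E=\Ww[[u_{1}]]$. Its formal group is that of the universal deformation
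$$C:\quad y^{2}+a_{1}xy+a_{3}y=x^{3},\qquad a_{i}\in\pi_{2i}E.$$
Here $a_{3}$ and the discriminant $\Delta$ are units, and $P=(0,0)$ is a point of order three.

The automorphism group $G_{24}=Q_{8}\rtimes C_{3}$ of $C_{0}$ is identified with $SL_{2}(\mathbb{F}_{3})$ by its action on the $3$-torsion. It acts on $E$ by commutative ring maps, and compatibly on $C$. The string orientation \cite{AHR} gives commutative ring maps
$$\MS\to\tmf\to E^{hG_{24}}\to E^{hQ_{8}}.$$
An account of $E$ and its group actions is given in \cite[\S\S 1--2]{BG}.

For $f\in Q_{8}$, the Weierstrass equation with coefficients $f(a_{1}),f(a_{3})$ describes the same curve $C$ with the same invariant differential. It is the normal form centred at a point $P_{f}$ of order three, which reduces to the translate of $P$ by the corresponding automorphism of $C_{0}$. Its first coordinate is $x-x_{f}$, where $x_{f}:=x(P_{f})\in\pi_{4}E$. In particular $x_{1}=0$.

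\begin{lem}\label{distinct}
If $f\neq\pm g$, then $x_{f}-x_{g}$ is a unit.
\end{lem}
\begin{proof}
The group $Q_{8}\leqslant SL_{2}(\mathbb{F}_{3})$ acts simply transitively on the eight points of order three of $C_{0}$. So $P_{f}\neq\pm P_{g}$ modulo the maximal ideal.
\end{proof}

\begin{thm}[Hahn--Shi {\cite[Theorems 1.1 and 1.9]{HS}}]\label{real}
With its action of $Z$, the spectrum $E$ is Real oriented. The restriction map $\pi^{Z}_{k(1+\sigma)}E\to\pi_{2k}E$ is an isomorphism for every $k$.
\end{thm}

By the second statement we may change a Real orientation by an arbitrary change of coordinate. We fix one whose underlying coordinate is $z=-x/y$. It provides $Z$-equivariant Thom classes for Real vector bundles \cite{HK}.

Finally we need the following parts of the computation of $\pi_{*}\tmf$ and of the spectral sequence
\begin{equation}\label{hfpss}
H^{s}(Q_{8};\pi_{t}E)\Longrightarrow\pi_{t-s}E^{hQ_{8}}.
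\end{equation}
Let $k_{0}$ be a generator of $H^{4}(Q_{8})=\Zz/8$. Up to units, $\kb$ is detected by $k_{0}\Delta$ and $w$ by $\eta k_{0}\Delta^{2}$.

\begin{thm}[\cite{Bauer}, \cite{BR}, \cite{BMQ}, \cite{DKLLW}]\label{known}\leavevmode
\begin{enumerate}
\item The class $\eta k_{0}^{4}\Delta^{5}\in H^{17}(Q_{8};\pi_{122}E)$ survives to a nonzero class on the $E_{\infty}$-page of \eqref{hfpss}. Up to a unit it detects $w\kb^{3}$.
\item The image of $\pi_{105}^{s}$ in $\pi_{105}\tmf$ is $(\Zz/2)^{2}$, spanned by $w\kb^{3}$ and $\eta c_{4}^{13}$. The second class is nonzero in filtration one of \eqref{hfpss}.
\item The group $\pi_{d}\tmf$ is torsion free for $d=36,55,78$, and has no $2$-torsion for $d=300,325$.
\end{enumerate}
\end{thm}

The class in part 1 is the one written $\eta\Delta\kb^{4}$ in the charts for $\tmf$. Only part 1 is needed to see that $[Sp(7)]\neq 0$.

\chapter{The Top of the Tower}\label{ch3}

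\section{The Polar Framing}

Let $K=Sp(r)$. Let $U$ be the space of quaternionic $r\times r$ matrices and let $s\subset U$ be the subspace of selfadjoint matrices. The group $K$ acts on $U$ and on itself by left multiplication, and on $s$ by conjugation. Polar decomposition gives an equivariant open embedding
$$s\times K\to U,\qquad(\alpha,k)\mapsto e^{\alpha}k,$$
and hence a collapse map $S^{U}\to S^{s}\wedge K_{+}$. This is the quaternionic form of the top map of Ullman's tower. The next lemma is the corresponding form of a null-homotopy in \cite[\S 6.2]{Ullman}.

\begin{lem}\label{null}
The composite $S^{U}\to S^{s}\wedge K_{+}\to S^{s}$ is $K$-equivariantly null.
\end{lem}
\begin{proof}
The composite sends an invertible matrix $B$ to $\frac{1}{2}\log(BB^{\dag})$ and a singular matrix to the basepoint. It factors through the proper map $B\mapsto BB^{\dag}$ to the cone of nonnegative selfadjoint matrices. The one-point compactification of that cone is contracted equivariantly by $\alpha\mapsto\alpha+t$ for $t\in[0,\infty]$.
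\end{proof}

The derivative of the embedding along $\{0\}\times K$ is a stable framing of $K$, which we call the polar framing. For $X$ in the Lie algebra it is given by
$$s\oplus T_{k}K\to U,\qquad(\alpha,Xk)\mapsto(\alpha+X)k.$$
It therefore differs from the right invariant framing by the map $K\to SO(U)$ given by right multiplication. As a $K$-module, $U$ is a sum of $r$ copies of the standard representation, and the standard representation induces an isomorphism $\pi_{3}K\cong\pi_{3}SO$. So the two string structures differ by $r$ times a generator of $H^{3}(K)$. We call this generator positive. The positive generators are compatible with the inclusions $Sp(r)\subset Sp(r+1)$.

\section{Twisted String Structures}

In the rest of this chapter $G$ is $Sp(n)$, $SU(n)$ with $n\geqslant 2$, or $Spin(n)$ with $n\geqslant 7$. Put $r(G)=n$, $\lfloor n/2\rfloor$ or $\lfloor n/4\rfloor$ respectively. For $1\leqslant r\leqslant r(G)$ the standard inclusion $Sp(r)\subset G$ is an isomorphism on $\pi_{3}$ and on $H^{3}$.

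\begin{defn}
Let $\gamma_{1}\in H^{3}(G)$ be the generator that restricts to the positive one. Put
$$J:=\tau(\gamma_{1})\in\MS^{0}(G),\qquad\Theta(k):=\langle J^{k},\mu\rangle\in\pi_{d}\MS.$$
\end{defn}

By (T2), $\Theta(k)$ is the bordism class of $G$ with its invariant string structure changed by $k\gamma_{1}$. In particular $\Theta(0)$ is the image of $[G]$. Null-bordisms of twisted framings obtained by fibring $G$ over a homogeneous space go back to \cite{AGP} and \cite{Mi07}. The version we need is the following.

\begin{prop}\label{vanish}
$\Theta(r)=0$ for $1\leqslant r\leqslant r(G)$.
\end{prop}
\begin{proof}
Let $K=Sp(r)$ and $X=G/K$. Then $X$ is $3$-connected and $\pi_{4}X$ is finite, so $H^{3}(X)=H^{4}(X)=0$. Every oriented virtual bundle on $X$ thus has a unique string structure.

Let $\mathbf{U}$ and $\mathbf{s}$ be the bundles on $X$ associated to $U$ and $s$. Applying the collapse map fibrewise to $G=G\times_{K}K$ gives a stable map
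$$X^{\mathbf{U}-\mathbf{s}}\to\Sigma^{\infty}_{+}G.$$
By Lemma \ref{null}, its composite with the projection to $\Ss$ is null.

The string structure on $TX+\mathbf{U}-\mathbf{s}$ gives a fundamental class in $\MS_{d}(X^{\mathbf{U}-\mathbf{s}})$. The pullback of this virtual bundle to $G$ is $TG$. The image of the fundamental class in $\MS_{d}(G)$ is the fundamental class of the resulting string structure on $G$. Hence that structure bounds.

To identify the structure we may restrict to the fibre $K$, since $H^{3}(G)\cong H^{3}(K)$. There it is given by the polar framing of $K$ together with a basis of $T_{eK}X$. On the other hand, a right invariant vector field on $G$ projects along $K$ to a constant vector in $T_{eK}X$. So the right invariant framing of $G$ restricts to the right invariant framing of $K$ together with a basis of $T_{eK}X$. The two string structures on $G$ therefore differ by $r\gamma_{1}$.
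\end{proof}

\section{Groups of Large Rank}

This section is not needed for Theorem \ref{main}. Let $h$ be the dual Coxeter number of $G$, which is $n+1$, $n$ or $n-2$ respectively.

\begin{lem}\label{period}
The function $\Theta$ has period $8$ after localizing at $2$, and period $3$ after localizing at an odd prime. Also $\Theta(k)=\pm\Theta(h-k)$.
\end{lem}
\begin{proof}
The standard representation gives a class $\rho\in\widetilde{KO}(\Sigma G)$ with $\lambda(\rho)=\pm\gamma_{1}$. Since $\Sigma G$ is $3$-connected, $\lambda(\psi^{l}\rho)=l^{2}\lambda(\rho)$. By the Adams conjecture \cite{Quillen}, the spherical fibration of $l^{e}(\psi^{l}\rho-\rho)$ is trivial for some $e$. Hence $J^{l^{e}(l^{2}-1)}=1$. As $J-1$ is nilpotent, it follows that $J^{l^{2}-1}=1$ at every prime not dividing $l$. Take $l=3$ and $l=2$.

The left and right invariant framings differ by the adjoint representation. So their string structures differ by $\epsilon h\gamma_{1}$, for a sign $\epsilon$ independent of $G$. Inversion exchanges the two framings and negates $\gamma_{1}$. Up to orientation it therefore carries the structure indexed by $k$ to the one indexed by $\epsilon h-k$. On $Sp(1)$, where $h=2$, inversion is the restriction of a linear map and so preserves the polar framing $k=1$. Hence $\epsilon=1$.
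\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Every simply connected simple group of rank at least $10$ is classical. All the groups in the statement have $r(G)\geqslant 3$. So at odd primes $\Theta(0)=\Theta(3)=0$ by Proposition \ref{vanish}.

Now work at $2$. If $r(G)\geqslant 8$, then $\Theta(0)=\Theta(8)=0$. This covers $Sp(n)$ for $n\geqslant 8$, $SU(n)$ for $n\geqslant 16$ and $Spin(n)$ for $n\geqslant 32$. If instead $h\equiv r$ modulo $8$ for some $1\leqslant r\leqslant r(G)$, then
$$\Theta(0)=\pm\Theta(h)=\pm\Theta(r)=0.$$
For $SU(n)$ with $9\leqslant n\leqslant 15$ take $r=n-8$. For $Spin(n)$ take $r=n-18$ if $19\leqslant n\leqslant 24$, and $r=n-26$ if $27\leqslant n\leqslant 31$.

The remaining groups $Spin(25)$ and $Spin(26)$ have dimensions $300$ and $325$. Their classes in $\pi_{*}\tmf$ are torsion with no odd part, so they vanish by Theorem \ref{known}(3).
\end{proof}

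\chapter{Building the Euler Class Formula}\label{ch4}

In this chapter and the next we fix $Z\leqslant F\leqslant Q_{8}$ and put
$$\Fb:=F/Z,\qquad m:=|\Fb|,\qquad n:=2m-1,\qquad G:=Sp(n),\qquad I:=\Ind_{Z}^{F}\sigma.$$
Thus $W=\rb\oplus 3I$. Let $A:=E^{G_{+}}$, with $F$ acting through $E$. We also write $J$ for the image of $J$ in $\pi^{F}_{0}A$.

\section{A Strict Unit}\label{strict}

Let $\Lambda:=\Sigma^{\infty}_{+}\Zz$. A $\Lambda$-module is a spectrum with an automorphism, or equivalently a local system of spectra on $S^{1}=B\Zz$. We regard $\Ss$ as a $\Lambda$-module with the identity automorphism.

The class $\gamma_{1}$ and the map $\tau$ give a map of spectra
$$H\Zz\to(\Sigma^{3}H\Zz)^{G_{+}}\to(gl_{1}\MS)^{G_{+}}.$$
It lifts to the connective cover $gl_{1}(\MS^{G_{+}})$ of the target. We obtain commutative ring maps
$$\Lambda\to\MS^{G_{+}}\to A$$
which send the generator of $\Zz$ to $J$. They are $F$-equivariant for the trivial actions on the first two terms.

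Let $Y$ be a $Z$-space with an invariant map $\delta:Y\to S^{1}$, and let $\tilde{Y}$ be the induced infinite cyclic cover. Write $\iota_{1}\in H^{1}(Y)$ for the class of $\delta$. An equivariant $\Lambda$-linear map $\Sigma^{\infty}_{+}\tilde{Y}\to A$ is the same as an equivariant section over $Y$ of the pullback of the local system $A$. By the construction of the $\Lambda$-algebra structure, this is the same as an equivariant section over $G\times Y$ of
\begin{equation}\label{line}
E\wedge_{\MS}L_{c},\qquad c=\pm\gamma_{1}\iota_{1}.
\end{equation}
The sign depends only on conventions.

\section{A Real Bundle}

From now on $Y:=U(2)$ and $\delta:=\det$. Every element of $Y$ has the form $B=e^{\pi it}q$ with $t\in\Rr$ and $q\in SU(2)$. Let $Z$ act by the adjugate $B\mapsto B^{\star}:=e^{\pi it}q^{-1}$. Then $\delta$ is invariant and $\tilde{Y}=\Rr\times SU(2)$, with deck transformation $(t,q)\mapsto(t+1,-q)$. Projection gives an equivalence
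\begin{equation}\label{cover}
\tilde{Y}\simeq S(1\oplus 3\sigma)
\end{equation}
of $Z\times\Zz$-spaces, where the generator of $\Zz$ acts antipodally on the unit sphere.

The ring $H^{*}(Y)$ is exterior on $\iota_{1}$ and a class $\iota_{3}$. The ring $H^{*}(G)$ is exterior on classes $\gamma_{j}\in H^{4j-1}(G)$ for $1\leqslant j\leqslant n$. We choose $\iota_3$ and the $\gamma_{j}$ with $j>1$ so that the odd Chern characters of the standard representations are
$$\pm(\iota_{1}+\iota_{3})\qquad\text{and}\qquad\pm\sum_{j=1}^{n}\frac{\gamma_{j}}{(2j-1)!}.$$

\begin{lem}\label{bundle}
Let $Z$ act trivially on $G$. There is a reduced Real virtual bundle $\zeta$ on $G\wedge Y$ with
$$\ch(\zeta)=\pm\Big(\sum_{j=1}^{n}\frac{\gamma_{j}}{(2j-1)!}\Big)(\iota_{1}+\iota_{3}).$$
\end{lem}
\begin{proof}
Let $\ell:S^{1}\times S^{1}\to S^{1}\wedge S^{1}\cong\Cc P^{1}$ be the collapse. Choose the homeomorphism so that $\ell(\bar{v},v')$ is the complex conjugate of $\ell(v,v')$. For $(g,B)\in G\times Y$ put
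$$\zeta'_{(g,B)}:=\bigoplus_{v,v'\in S^{1}}\ker(g-v)\otimes\ker(B-v')\otimes\ell(v,v')\ \subset\ \Cc^{2n}\otimes\Cc^{2}\otimes\Cc^{2}.$$
The projection onto this subspace depends continuously on $(g,B)$, by the functional calculus for the commuting unitary maps $g\otimes 1$ and $1\otimes B$. So $\zeta'$ is a vector bundle. It is constant on $G\vee Y$. Let $\zeta$ be $\zeta'$ minus this constant bundle.

Let $j_{1}$ and $j_{2}$ be the quaternionic structures on $\Cc^{2n}$ and $\Cc^{2}$. Since $g$ commutes with $j_{1}$, the map $j_1$ carries $\ker(g-v)$ to $\ker(g-\bar{v})$. Since $j_{2}Bj_{2}^{-1}=(B^{\star})^{-1}$, the map $j_2$ carries $\ker(B-v')$ to $\ker(B^{\star}-v')$. The tensor product of $j_{1}$, $j_{2}$ and complex conjugation is thus an antilinear involution carrying $\zeta'_{(g,B)}$ to $\zeta'_{(g,B^{\star})}$. This is the Real structure.

To compute the Chern character, note that $\zeta$ is the restriction of a bundle on $U(2n)\times U(2)$. Pull it back to the space of pairs of unitary maps with chosen eigenlines; this is injective in rational cohomology. There $\zeta$ is the sum, over all pairs of eigenlines, of their tensor product times the Bott class of the torus of the two eigenvalues. So $\ch(\zeta)$ is, up to sign, the product of the two odd Chern characters.
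\end{proof}

\begin{prop}\label{Phi}
There is a $Z$-equivariant $\Lambda$-linear map $\Phi:\Sigma^{\infty}_{+}\tilde{Y}\to A$ whose values at the two fixed points $\pm 1$ of \eqref{cover} are $\Phi(1)=1$ and $\Phi(-1)=J$ in $\pi^{Z}_{0}A$.
\end{prop}
\begin{proof}
The space $G\wedge Y$ is $3$-connected. Hence so is $EZ_{+}\wedge_{Z}(G\wedge Y)$, and its fourth cohomology group injects into $H^{4}(G\wedge Y)$. The real virtual bundle that $\zeta$ defines on this Borel construction is therefore spin, and its class $\lambda$ can be computed nonequivariantly. We find $\lambda(\zeta)=\ch_{2}(\zeta)=\pm\gamma_{1}\iota_{1}$.

Replacing $\zeta$ by $-\zeta$ if necessary, (T1) identifies $E\wedge S^{-\zeta}$ equivariantly with the local system \eqref{line}. The Real Thom class of $\zeta$ is an equivariant section of $E\wedge S^{-\zeta}$ which generates every fibre. By Section \ref{strict} it defines a map $\Phi$ for which $\Phi(1)$ is a unit. Divide by this unit. The deck transformation carries $1$ to $-1$, so $\Phi(-1)=J$ by $\Lambda$-linearity.
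\end{proof}

Let $e_{3\sigma}:S^{0}\to S^{3\sigma}$ be the Euler class. The next result says that $1-J$ is divisible by $e_{3\sigma}$, and that the quotient is killed by $1-J$ in a specified way.

\begin{prop}\label{xi}
There is a $Z$-equivariant $\Lambda$-linear map $\xi:S^{3\sigma}\to A$, with $\Zz$ acting trivially on the source, such that $\xi\circ e_{3\sigma}=1-J$ in $\pi^{Z}_{0}A$.
\end{prop}
\begin{proof}
The cofibre sequence $S(1\oplus 3\sigma)_{+}\to S^{0}\to S^{1\oplus 3\sigma}$ has a $Z\times\Zz$-equivariant boundary map
$$\partial:\Sigma^{-1}S^{1\oplus 3\sigma}\to\Sigma^{\infty}_{+}S(1\oplus 3\sigma)\simeq\Sigma^{\infty}_{+}\tilde{Y}.$$
As a $Z$-spectrum its source is $S^{3\sigma}$. Naturality for the inclusion of the trivial summand shows that $\partial\circ e_{3\sigma}=[1]-[-1]$, for a suitable orientation of that summand.

The generator of $\Zz$ acts on $E\wedge\Sigma^{-1}S^{1\oplus 3\sigma}$ by an element of $\pi^{Z}_{0}E$. Its underlying class is the degree of $-1$ on $\Rr^{4}$, which is $1$. By Theorem \ref{real} the element is itself $1$. So we may identify $E\wedge\Sigma^{-1}S^{1\oplus 3\sigma}$, as an equivariant $E\wedge\Lambda$-module, with $E\wedge S^{3\sigma}$ carrying the trivial action of $\Zz$. Define $\xi$ to be the composite
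\begin{equation}\label{defxi}
S^{3\sigma}\to E\wedge S^{3\sigma}\xrightarrow{\ \partial\ }E\wedge\tilde{Y}_{+}\xrightarrow{\ \Phi\ }A.
\end{equation}
Then $\xi\circ e_{3\sigma}=\Phi(1)-\Phi(-1)=1-J$.
\end{proof}

\section{Taking the Norm}

We now take norms from $Z$ to $F$ in $\Lambda$-modules. The trivial module $\Ss$ is $\Sigma^{\infty}_{+}\Rr$, with $\Zz$ acting freely by translation. Hence
$$N\Ss=\Sigma^{\infty}_{+}\big(\Rr^{\Fb}/\Zz^{\Fb}_{0}\big),$$
where the subscript $0$ denotes vectors with coordinate sum zero. The group $F$ permutes the coordinates, and $\Zz=\Zz^{\Fb}/\Zz^{\Fb}_{0}$ acts by translation. Orthogonal projection retracts this space equivariantly onto the torus
$$\Tt:=\Rr^{\Fb}_{0}/\Zz^{\Fb}_{0}=\Big\{\theta\in(\Rr/\Zz)^{\Fb}:\ \sum_{f}\theta_{f}=0\Big\}.$$
The translate of the origin by $k\in\Zz$ is carried to the fixed point
$$p_{k}:=-\tfrac{k}{m}(1,\ldots,1).$$
The tangent bundle of $\Tt$ is $\Tt\times\rb$. So $\Tt$ has an equivariant fundamental class $[\Tt]:S^{\rb}\to\Sigma^{\infty}_{+}\Tt$.

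\begin{lem}\label{torus}
There are elements $q_{k}$ of the Burnside ring of $\Fb$ such that
$$[\Tt]\circ e_{\rb}=[p_{0}]+\sum_{k=1}^{m-1}q_{k}[p_{k}].$$
\end{lem}
\begin{proof}
We prove this in the genuine equivariant group $\pi_{0}^{\Fb}(\Sigma^{\infty}_{+}\Tt)$. By the tom Dieck splitting, this group is generated by the transfers of the components of $\Tt^{B}$, as $B$ runs over the subgroups of $\Fb$.

The components of $\Tt^{B}$ are distinguished by the sum of the coordinates over $\Fb/B$, which lies in $\frac{1}{|B|}\Zz/\Zz$. At $p_{k}$ this sum is $-k/|B|$. So every component contains some $p_{k}$ with $1\leqslant k\leqslant|B|$. If $B$ is proper, then $k\leqslant m-1$. Thus every transfer from a proper subgroup is a combination of the classes $[\Fb/B][p_{k}]$ with $1\leqslant k\leqslant m-1$.

The remaining generators are $[p_{0}],\ldots,[p_{m-1}]$. Their coefficients are read off on geometric fixed points. Since $\rb$ has no nonzero fixed vectors, the geometric fixed point class of $[\Tt]\circ e_{\rb}$ is the fundamental class of the finite set $\Tt^{\Fb}$. So each coefficient is $1$.
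\end{proof}

\begin{lem}\label{normpoly}
There are elements $n_{k}\in\pi^{F}_{0}\Ss$ such that $N(1-J)=1+\sum_{k=1}^{m}n_{k}J^{k}$.
\end{lem}
\begin{proof}
The element $1-J$ is the image of the map $(1,-1):\Ss\to\Sigma^{\infty}_{+}\{0,1\}\subset\Lambda$. Its norm factors through the addition map
$$\Sigma^{\infty}_{+}\{0,1\}^{\Fb}\to\Sigma^{\infty}_{+}\{0,\ldots,m\}\subset\Lambda.$$
The component at $0$ is the norm of $1$.
\end{proof}

\begin{defn}\label{defu}
Let $v\in\pi^{F}_{W}A$ be the composite
$$S^{W}=S^{3I}\wedge S^{\rb}\xrightarrow{\ 1\wedge[\Tt]\ }S^{3I}\wedge\Tt_{+}\simeq N(S^{3\sigma})\xrightarrow{\ N\xi\ }A.$$
Put $u:=\langle v,\mu\rangle\in\pi^{F}_{d+W}E$.
\end{defn}

\begin{prop}\label{euler}
$[G]=e_{W}\cdot u$ in $\pi_{d}E^{hF}$.
\end{prop}
\begin{proof}
By naturality of the norm and Proposition \ref{xi},
$$N\xi\circ(e_{3I}\wedge p_{0})=N(\xi\circ e_{3\sigma})=N(1-J).$$
Since $N\xi$ is $\Lambda$-linear, replacing $p_{0}$ by $p_{k}$ multiplies this by $J^{k}$. Lemmas \ref{torus} and \ref{normpoly} now give
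$$e_{W}\cdot v=\Big(1+\sum_{k=1}^{m-1}q_{k}J^{k}\Big)\Big(1+\sum_{k=1}^{m}n_{k}J^{k}\Big)=1+\sum_{k=1}^{n}c_{k}J^{k}$$
for certain $c_{k}\in\pi_{0}^{F}\Ss$. Pairing with $\mu$, we obtain
$$e_{W}\cdot u=[G]+\sum_{k=1}^{n}c_{k}\Theta(k).$$
The sum vanishes by Proposition \ref{vanish}.
\end{proof}

\chapter{The Unit}\label{ch5}

\section{Passing to Rational Cohomology}

We now compute the underlying class $|u|\in\pi_{*}E$ of $u$. Since $\pi_{*}E$ is torsion free, we may do so rationally.

Let $t$ be the logarithm of the formal group of $C$, so that $dt=dx/(2y+a_{1}x+a_{3})$. Regard $x$, $y$ and $z=-x/y$ as Laurent series in $t$ over $\pi_{*}E\otimes\Qq$, and put
$$\varphi(t):=\log(z(t)/t).$$
Primes denote derivatives in $t$. Elements of $F$ act on series through their coefficients. For a power series $\psi=\sum_{i}\psi_{i}t^{i}$ put
$$\gamma(\psi):=\sum_{j=1}^{n}\psi_{2j-1}\gamma_{j}\ \in\ H^{*}(G;\pi_{*}E\otimes\Qq).$$
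This depends only on the odd part of $\psi$. In the products below, $f$ runs over a set of coset representatives for $\Fb$ which contains $1$. Put
$$\alpha_{f}:=\gamma(f\varphi'),\qquad\beta_{f}:=\gamma(f\varphi'').$$

\begin{prop}\label{rational}
$\displaystyle|u|=\pm\Big\langle\prod_{f}\beta_{f}\prod_{f\neq 1}(\alpha_{f}-\alpha_{1}),\ \mu\Big\rangle$.
\end{prop}
\begin{proof}
The null-homotopy in (T3) factors the commutative ring map $\Lambda\to A_{\Qq}$ through the augmentation $\Lambda\to\Ss$, compatibly with the action of $F$. So a $\Lambda$-linear map $X\to A_{\Qq}$ is the same as a map $X\wedge_{\Lambda}\Ss\to A_{\Qq}$. This correspondence respects products and the action of $F$. We trace it through the three steps of the construction.

\emph{The map $\Phi$.} It corresponds to a class $\Psi\in H^{*}(G\times Y;\pi_{*}E\otimes\Qq)$. This is the ratio of the complex Thom class of $\zeta$ to its rational spin Thom class. That ratio is $1$ on $G\times\{1\}$, so the normalization in Proposition \ref{Phi} does not affect it. The complex Thom class is the ordinary one times $\exp\sum_{i}\varphi(t_{i})$, where the $t_i$ are the Chern roots. Hence
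$$\Psi=\exp\sum_{k}(\varphi_{k}-b_{k})\,k!\ch_{k}(\zeta).$$
By Lemma \ref{bundle}, with one common sign,
$$(2j)!\ch_{2j}(\zeta)=\pm 2j\,\gamma_{j}\iota_{1},\qquad(2j+1)!\ch_{2j+1}(\zeta)=\pm(2j+1)(2j)\,\gamma_{j}\iota_{3}.$$
The series $b$ is even, so $\gamma(b'')=0$. Putting $\alpha:=\alpha_{1}-\gamma(b')$, we get
$$\Psi=(1\pm\alpha\iota_{1})(1\pm\beta_{1}\iota_{3}).$$

\emph{The map $\xi$.} Applying $-\wedge_{\Lambda}\Ss$ to the middle map of \eqref{defxi} gives an $E$-linear map
$$E\wedge S^{3}\wedge S^{1}_{+}\to E\wedge Y_{+}.$$
It comes from a map of local systems on $S^{1}$, so pullback along it is linear over $H^{*}(S^{1})$. The pullback of $1$ is zero, because $\partial$ followed by the projection to $\Ss$ is equivariantly null. The pullback of $\iota_{3}$ is the generator of $H^{3}(S^{3})$ up to sign; there is no further term because $\pi_{1}E=0$. Therefore $\xi$ corresponds to the threefold suspension of
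$$\pm\beta_{1}(1\pm\alpha\iota_{1})\ \in\ H^{*}(G\times S^{1};\pi_{*}E\otimes\Qq).$$

\emph{The norm.} The underlying map of $N\xi$ corresponds to the external product of the conjugates of this class. This is a suspension of
$$\pm\prod_{f}\beta_{f}\cdot\exp\Big(\pm\sum_{f}f(\alpha)\,\iota_{1,f}\Big)\ \in\ H^{*}\big(G\times(\Rr/\Zz)^{\Fb};\pi_{*}E\otimes\Qq\big),$$
where $\iota_{1,f}$ is the generator of the $f$th circle. On the subtorus $\Tt$ we have $\sum_{f}\iota_{1,f}=0$. So evaluating the exponential on $[\Tt]$ gives $\pm\prod_{f\neq 1}(f(\alpha)-\alpha)$. The coefficients of $b$ are fixed by $F$, so $f(\alpha)-\alpha=\alpha_{f}-\alpha_{1}$.
\end{proof}

\section{The Determinant}

\begin{lem}\label{odd}
The odd parts of $\varphi'$ and $\varphi''$ are
$$-\frac{1}{t}-\frac{x'}{2x}\qquad\text{and}\qquad\frac{3a_{3}x'}{2x^{2}}.$$
\end{lem}
\begin{proof}
The series $x$ is even. Put $\bar{y}(t):=y(-t)=-y-a_{1}x-a_{3}$. The equation of $C$ gives $y\bar{y}=-x^{3}$ and $y'=3x^{2}-a_{1}y$. Hence $z(t)z(-t)=-1/x$, and
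$$\varphi(t)+\varphi(-t)=-\log(t^{2}x),\qquad\varphi(t)-\varphi(-t)=\log(-\bar{y}/y).$$
Differentiating the first identity gives the first formula. For the second, note that
$$\frac{y'}{y}=-\frac{3\bar{y}}{x}-a_{1},\qquad\frac{\bar{y}'}{\bar{y}}=\frac{3y}{x}+a_{1}.$$
The derivative of $\log(-\bar{y}/y)$ is therefore $-a_{1}-3a_{3}/x$. Differentiate once more.
\end{proof}

\begin{prop}\label{unit}
For any ordering of the coset representatives,
$$|u|=\pm\,3^{m}\prod_{f}f(a_{3})\prod_{f<g}(x_{f}-x_{g})^{4}.$$
In particular $|u|$ is a unit.
\end{prop}
\begin{proof}
The element $f$ carries the series $x$ to $x-x_{f}$. Lemma \ref{odd} therefore gives
$$\alpha_{f}-\alpha_{1}=-\gamma\Big(\frac{x'}{2}\Big(\frac{1}{x-x_{f}}-\frac{1}{x}\Big)\Big),\qquad\beta_{f}=3f(a_{3})\,\gamma\Big(\frac{x'}{2(x-x_{f})^{2}}\Big).$$
For $k\geqslant 1$ put $\varepsilon_{k}:=\gamma(x'x^{-k-1}/2)$. Since $x=t^{-2}+\cdots$, the series $x'x^{-k-1}/2$ begins with $-t^{2k-1}$. So $\varepsilon_{k}=0$ for $k>n$, and the classes $-\varepsilon_{1},\ldots,-\varepsilon_{n}$ are related to $\gamma_{1},\ldots,\gamma_{n}$ by a unitriangular matrix. In particular $\langle\varepsilon_{1}\cdots\varepsilon_{n},\mu\rangle=\pm 1$. Expanding in powers of $x^{-1}$, we find
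$$\alpha_{f}-\alpha_{1}=-\sum_{k=1}^{n}x_{f}^{k}\,\varepsilon_{k},\qquad\beta_{f}=3f(a_{3})\sum_{k=1}^{n}kx_{f}^{k-1}\,\varepsilon_{k}.$$

The classes $\varepsilon_{k}$ anticommute. By Proposition \ref{rational}, $|u|$ is thus $\pm 3^{m}\prod_{f}f(a_{3})$ times the determinant of the $n\times n$ matrix with rows
$$(x_{f}^{k})_{1\leqslant k\leqslant n}\quad(f\neq 1),\qquad(kx_{f}^{k-1})_{1\leqslant k\leqslant n}\quad(\text{all }f).$$
Adjoin the column $k=0$, and the row $(1,0,\ldots,0)$ belonging to $x_{1}=0$. This does not change the determinant, up to sign. The result is the $2m\times 2m$ confluent Vandermonde matrix, which evaluates a polynomial of degree less than $2m$ and its derivative at the $m$ points $x_{f}$. Its determinant is $\pm\prod_{f<g}(x_{f}-x_{g})^{4}$.

The last claim follows from Lemma \ref{distinct}, since $3$ and $a_{3}$ are units.
\end{proof}

Propositions \ref{euler} and \ref{unit} together prove Theorem \ref{formula}.

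\begin{rem}
For $F=Z$ the theorem says that $[Sp(1)]=e_{3\sigma}u$ with $|u|=\pm 3a_{3}$. This agrees with the known description of $\nu$ in the $C_{2}$-equivariant homotopy of topological modular forms of level three \cite{HM}.
\end{rem}

\chapter{The Class of Sp(7)}\label{ch6}

\section{Detection}

Now take $F=Q_{8}$, so that $G=Sp(7)$ and $d=105$. The representation $I$ is $\Hh$ with the action by left multiplication. The representation $\rb$ is the space of imaginary quaternions with the action by conjugation. Both are orientable. So the versions of \eqref{hfpss} graded by these representations have the same $E_{2}$-terms as \eqref{hfpss}, up to a shift, and they are compatible with products.

\begin{lem}\label{delta}
$|u|=c\Delta^{5}$ for a unit $c\in\Ww$.
\end{lem}
\begin{proof}
The element $f(a_{3})$ is the value of $x'=2y+a_{1}x+a_{3}$ at $P_{f}$. By Proposition \ref{unit}, $|u|^{2}$ is therefore a symmetric expression in the four pairs $\pm P_{f}$ of points of order three. It is unchanged by any change of Weierstrass coordinates that preserves the differential. The same expression defines a modular form of level one and weight $120$ over $\Qq$, possibly with a pole at the cusp, which vanishes on no smooth curve. Such a form is a constant multiple of $\Delta^{10}$. So $|u|/\Delta^{5}$ is a unit of $\Ww[[u_{1}]]$ whose square is constant, and hence is itself constant.
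\end{proof}

Let $\chi:S^{I}\to S^{\rb}$ be the extension of the proper equivariant map $q\mapsto qi\bar{q}$. Then $e_{\rb}=\chi\circ e_{I}$, and the underlying stable class of $\chi$ is the Hopf element $\eta$.

\begin{lem}\label{hopf}
The image of $\chi$ in $\pi^{F}_{I-\rb}E$ is detected by the class $\eta\in H^{1}(Q_{8};\pi_{2}E)$.
\end{lem}
\begin{proof}
Its underlying class lies in $\pi_{1}E=0$, so it has filtration at least one. Restriction to the $1$-skeleton $\Gamma$ of $BQ_{8}$ is injective on $H^{1}$ with any local coefficients. So it suffices to compare $\chi$ with $\eta$ over $\Gamma$.

The bundles associated to $I$ and $\rb$ are trivial over $\Gamma$, which we take to be a wedge of circles. After trivializing them, $\chi$ becomes a stable cohomotopy class of $\Gamma$ which restricts to $\eta$ at the vertex. It differs from $\eta$ by a sum of classes supported on the $1$-cells, with coefficients in $\pi_{2}^{s}$. These vanish in $E$-theory, because $\pi_{2}^{s}\to\pi_{2}E$ is zero.
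\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{formula},
$$[Sp(7)]=e_{\rb}\,e_{I}^{3}\,u=\chi\,e_{I}^{4}\,u\quad\text{in }\pi_{105}E^{hQ_{8}}.$$
The class $e_{I}$ is detected by the cohomological Euler class of $I$. This generates $H^{4}(Q_{8})$, because $Q_{8}$ acts freely on the unit sphere of $I$. By Lemmas \ref{delta} and \ref{hopf}, the class $[Sp(7)]$ therefore has filtration at least $17$ and is represented by a multiple of
$$\eta k_{0}^{4}\Delta^{5}\in H^{17}(Q_{8};\pi_{122}E)$$
by a unit of $\Ww$. The spectral sequence is $\Ww$-linear, so this class is nonzero on the $E_{\infty}$-page by Theorem \ref{known}(1). Hence $[Sp(7)]$ is nonzero in $\pi_{105}E^{hQ_{8}}$. It follows that it is nonzero in $\pi_{105}\tmf$, in $\pi_{105}\MS$ and in $\pi_{105}^{s}$.

By Theorem \ref{known}(2), the only nonzero element in the image of $\pi_{105}^{s}\to\pi_{105}\tmf$ with filtration greater than one is $w\kb^{3}$.
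\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
For $n=1,2,3$ the table in Chapter 1 gives the images $\nu$, $\beta_{1}$ and $\eta\kb$, which are nonzero in $\pi_{*}\tmf$. For $n=4,5,6$ the class is torsion of degree $36$, $55$ or $78$, so it vanishes by Theorem \ref{known}(3). The case $n=7$ is Theorem \ref{main}. The case $n\geqslant 8$ follows from Theorem \ref{large}.
\end{proof}

\begin{rem}\label{gap}
A revised proof of the vanishing statement of \cite{Mi16} is given in \cite{Mi22}. It chooses a circle $S\subset G$ and applies the complex $J$-homomorphism to the product of the Bott class and the canonical line bundle on $G/S$. The class $[G]$ is obtained by evaluating the result on $G/S$, and the proof concludes that the result is itself zero at the primes $2$ and $3$. This cannot happen when $G$ is simply connected. In that case $\pi_{2}(G/S)\cong\pi_{1}S$, so the canonical line bundle pulls back to the Hopf bundle along some map $S^{2}\to G/S$. The pullback of the class in question then has a generator of $\pi_{3}^{s}$ as its component on the top cell.
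\end{rem}

\section{The Conjecture}

Our construction has no further cases, since $Q_{8}$ is a maximal finite $2$-subgroup of the automorphism group of the formal group of $C_{0}$. Corollary \ref{list} and the framed vanishing of $Sp(8n)$ in \cite{Mi07} suggest the following corrected form of the statement in \cite{Mi16}.

\begin{conjecture}
$[Sp(n)]=0$ in $\pi_{*}^{s}$ unless $n\in\{1,2,3,7\}$.
\end{conjecture}

We have no proof of this. The periodicity in Lemma \ref{period} holds because string bordism sees a change of framing only through its class in $H^{3}$, and this is not so for framed bordism. The pattern $1,3,7$ makes the groups $Sp(2^{k}-1)$ the natural test cases, beginning with $Sp(15)$.

\end{document}
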